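\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\cN{\mathcal N}\def\cB{\mathcal B}\def\fc{\mathfrak c}
\def\bA{\mathbf A}\def\bL{\mathbf L}\def\bR{\mathbf R}\def\bff{\mathbf f}
\def\wt{\widetilde}\def\ov{\overline}\def\la{\lessapprox}
\def\jb#1{\langle #1\rangle}
\def\wick#1{\mathopen{:}#1\mathclose{:}}

\begin{document}
\title[Gibbs dynamics below the half-wave exponent]{Strong Gibbs dynamics
for the fractional NLS below the half-wave exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic fractional NLS on the circle with Gibbsian data. Strong
solutions were known when the dispersion exponent satisfies $\alpha>1$. We
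construct them for $\frac{24}{25}<\alpha<1$, where the data have negative
regularity. After a phase renormalization, the smooth solutions with
truncated data converge almost surely, globally in time, to a flow
preserving the Gibbs measure. A large class of Galerkin schemes has the same
limit. The proof differentiates the Galerkin flow with respect to its cutoff
and supplements the linearized equation with an equation for the variation
of the density.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
We consider the defocusing cubic fractional Schr\"odinger equation
\begin{equation}\label{FNLS}
i\partial_tu+|D_x|^\alpha u+|u|^2u=0,\qquad (t,x)\in\R\times\T,
\end{equation}
and ask how little dispersion is enough to define its flow on the support of
the Gibbs measure.

Sun and Tzvetkov proved that the smooth solutions with truncated Gibbsian
data converge almost surely, first for $\alpha>\frac65$ \cite{ST1} and then
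for $\alpha>\frac{31-\sqrt{233}}{14}$ \cite{ST2}. Liang and Wang \cite{LW}
constructed the invariant flow for every $\alpha>1$ as a limit of Galerkin
approximations. They showed that the second Picard iterate has no smoothing
at $\alpha=1$, and they expected the range $\alpha>1$ to be optimal. For
$\alpha\le1$ the data are no longer functions. To our knowledge, only weak
solutions were available there, obtained by compactness for $\alpha=1$
\cite{BTT} and for $\frac78<\alpha\le1$ \cite{ST1}. That method gives
convergence in law along a subsequence, without uniqueness or the flow
property. For the problem on $\T^2$ with $\frac{29}{15}<\alpha<2$, see
\cite{WYZZ}. We show that strong solutions also exist on the other side of
$\alpha=1$.

\subsection{Setup and the main result}
Integrals over $\T$ are normalized. Let $\mu$ be the law of
\[
\phi=\sum_{k\in\Z}\nu_k^{1/2}g_ke^{ikx},\qquad \nu_k=(1+|k|^\alpha)^{-1},
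\]
where the $g_k$ are independent standard complex Gaussians. Let $\Pi_n$ be
the projection on $|k|\le n$. Fix $C_0\ge2$. A Fourier multiplier
$S:\Z\to[0,1]$ is \emph{admissible at scale $n$} if it equals $1$ for
$|k|\le n$, vanishes for $|k|>C_0n$, and has total variation at most $C_0$.
Put
\[
c_k=S_k^2\nu_k,\quad \fc_S=\sum_kc_k,\quad \cN(v)=(|v|^2-2\fc_S)v,\quad
W_S(u)=\frac12\int_\T\big(|Su|^4-4\fc_S|Su|^2+2\fc_S^2\big),
\]
and write $\fc_n=\fc_{\Pi_n}$. The probability measure
$d\rho_S=Z_S^{-1}e^{-W_S}d\mu$ is invariant under the Galerkin equation
\begin{equation}\label{Gal}
i\partial_tu+|D_x|^\alpha u+S\cN(Su)=0,\qquad u|_{t=0}=\phi,
\end{equation}
by Liouville's theorem and the conservation of mass and energy. For
$\alpha>\frac78$, the $W_S$ converge to a limit $W$ as the scale tends to
infinity, and the Gibbs measure $d\rho=Z^{-1}e^{-W}d\mu$ is equivalent to
$\mu$ (see Section~\ref{toolbox}). Similarly, $\cN(Su)$ converges in
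$L^2(\mu;H^{-1})$ to a limit $\wick{|u|^2u}$.

Let $u_n$ be the solution of \eqref{FNLS} with data $\Pi_n\phi$. It is
global and smooth when $\alpha>\frac23$ (\cite{Th}; see
\cite[Theorem 4]{ST1}).

\begin{theorem}\label{main}
Assume that $\frac{24}{25}<\alpha<2$, $\alpha\neq1$, and
$\sigma_0<\frac{\alpha-1}2$. Then $e^{-2i\fc_nt}u_n$ converges almost surely
in $C(\R;H^{\sigma_0}(\T))$ to a limit $u(t)=\Phi(t)\phi$, which is a
distributional solution of
\begin{equation}\label{Wick}
i\partial_tu+|D_x|^\alpha u+\wick{|u|^2u}=0 .
\end{equation}
Every $\Phi(t)$ preserves $\rho$, and for all $t,s\in\R$ we have
$\Phi(t+s)=\Phi(t)\circ\Phi(s)$ almost everywhere.
\end{theorem}

\begin{theorem}\label{galerkin}
Assume that $\frac{24}{25}<\alpha<1$ and $\sigma_0<\frac{\alpha-1}2$. For
each $n$, let $S_n$ be admissible at scale $n$ and let $u^{(n)}$ solve
\eqref{Gal} with $S=S_n$. Then $S_nu^{(n)}$ converges almost surely in
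$C(\R;H^{\sigma_0}(\T))$ to $\Phi(t)\phi$. In particular, the limit does not
depend on the sequence $(S_n)$.
\end{theorem}

For $\alpha>1$ the constants $\fc_n$ converge, so the phase may be omitted.
Thus Theorem~\ref{main} contains \cite[Theorem 2]{ST2} and answers
\cite[Question 1.1]{ST2} for the approximation considered there. The flow in
that range is the one constructed in \cite{LW}. The new range is $\alpha<1$.

The threshold $\frac{24}{25}$ is technical. The natural goal is
$\alpha>\frac34$, the range in which $W_S$ converges in $L^2(\mu)$. We do
not reach it, and we do not treat $\alpha=1$.

\subsection{Difficulties and the strategy}
Let $\alpha=1-a<1$. A frequency block $v_K$ of the solution has size
$K^{a/2}$ and group velocity $K^{-a}$. The linearized equation contains the
operator
\[
z\longmapsto i\,v_K\,P_{\rm low}\mathrm{Re}(\ov v_Kz),
\]
which has norm about $K^a$ and hardly oscillates in time. It cannot be
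treated as a perturbation. However, it essentially rotates the phase of
$v_K$, and such a rotation does not change the density $|v_K|^2$.

We therefore take the variation of the low-frequency part of the density as
an additional unknown. Its equation has small coefficients, because of two
commutator cancellations. This is a dual form of the paracontrolled ideas of
\cite{GIP,Br,DNY1}. The enlarged system is a linear Young equation
\cite{Yo}; Young integrals were used for dispersive equations in \cite{Gu}.

We apply this system to the derivative of the Galerkin solution along a
segment of multipliers. Each point of the segment has its own invariant
measure. As in the work of Bourgain and Bulut \cite{BB}, invariance turns
Gaussian estimates into bounds along the nonlinear flow. The Gaussian
estimates rest on the random tensor bound of Deng, Nahmod and Yue
\cite{DNY2}.

\medskip\noindent{\bf Organization of the article.}
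Section~\ref{prelim} collects preliminaries. In Section~\ref{key} we
introduce the enlarged system, state two key propositions, and deduce the
theorems from them. Section~\ref{osc} treats time oscillations along the
stationary flow. Sections~\ref{secL} and~\ref{secR} contain the multilinear
estimates.

\section{Notations and preliminaries}\label{prelim}

\subsection{General notations}
Throughout,
\[
a=\max(1-\alpha,0),\qquad \eta=\tfrac1{25},\qquad\text{so that } a<\eta .
\]
We fix $T$ and work on $[0,T]$; negative times follow by conjugation.
Constants may depend on $\alpha,T,C_0$, and $\kappa>0$ denotes a small
constant depending on $\alpha$. We write $\omega_k=|k|^\alpha$,
$U(t)=e^{it|D_x|^\alpha}$ and $\wt f(t)=U(-t)f(t)$. The Fourier coefficients
of $f$ are $f_k$. When $k=k_1-k_2+k_3$, we put
$\Omega=\omega_{k_1}-\omega_{k_2}+\omega_{k_3}-\omega_k$.

The letters $J,K,L,N,Q$ are dyadic, and $L\ll K$ means $L\le K/100$. We
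denote by $P_K$ the projection on $B_K=\{K/2<|k|\le K\}$, with
$B_1=\{|k|\le1\}$. We have
\begin{equation}\label{conv}
\sum_{|k|\le K}\nu_k\lesssim K^a,\qquad
(\nu*\nu)_m\lesssim\jb m^{a-\alpha},\qquad
(\nu*\nu*\nu)_m\lesssim\jb m^{2a}\nu_m .
\end{equation}
The part of $\nu*\nu$ in which one frequency is $\gtrsim L$ is
$O(L^{a-\alpha})$.

\subsection{Spaces for functions and operators}
Let $b>\frac12$ be close to $\frac12$. For a function $F$ with values in a
Banach space, or a strongly continuous family of operators, set
\[
\|F\|_*=\sup_{I\subset[0,T]}|I|^{-b}\Big\|\int_IF(t)\,dt\Big\|,
\]
where $I$ ranges over intervals. H\"older's inequality gives
$\|F\|_*\le\|F\|_{L^{1/(1-b)}_t}$. Young's inequality \cite{Yo} gives
\begin{equation}\label{young}
\|\bA\xi\|_*\lesssim\|\bA\|_*\|\xi\|_{C^b},
\end{equation}
where the H\"older norm includes the supremum norm. Applying it on
consecutive intervals of length $c(1+\|\bA\|_*)^{-1/b}$, we see that a $C^1$
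solution of $\xi'=\bA\xi+\bff$ satisfies
\begin{equation}\label{linear}
\|\xi\|_{C^b}\le e^{C(1+\|\bA\|_*)^2}\big(\|\xi(0)\|+\|\bff\|_*\big).
\end{equation}

\subsection{Counting lemma and the Strichartz inequality}

\begin{lemma}\label{count}
Let $m\in\Z$ and let $\mathcal I$ be an interval of length one. The number
of $p\in B_L$ is
\begin{itemize}
\item[(i)] $\lesssim L^{1+a}/\min(\jb m,L)$ if we require
$\omega_p-\omega_{p-m}\in\mathcal I$;
\item[(ii)] $\lesssim L^{(1+a)/2}$ if we require
$\omega_p+\omega_{p-m}\in\mathcal I$;
\item[(iii)] $\lesssim L^a$ in either case, if we also require $|p-m|\ge4L$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is trivial for $m=0$. Otherwise the phases are monotone on $O(1)$
intervals. Their derivatives are bounded below by multiples of
$\min(|m|,L)L^{\alpha-2}$, $\min(|2p-m|,L)L^{\alpha-2}$ and $L^{\alpha-1}$,
respectively. In (ii), count separately the $p$ with
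$|2p-m|\le L^{1-\alpha/2}$.
\end{proof}

If each unit interval contains $\Omega$ for at most $M$ values of $p$, then
for $|I|\le T$ and $\gamma\ge1$,
\begin{equation}\label{sumOmega}
\sum_p\Big|\int_Ie^{it\Omega}dt\Big|^2\lesssim M|I|,\qquad
\sum_p(\gamma+|\Omega|)^{-2}\lesssim M/\gamma .
\end{equation}

For $\alpha<1$, van der Corput's second derivative test bounds the kernel of
$U(t)P_K$ by $CK^{(1+a)/2}|t|^{-1/2}$ for $|t|\le T$. The $TT^*$ argument
gives $\|U(t)P_K\|_{L^2\to L^4_tL^\infty_x}\lesssim K^{(1+a)/4}$. We
interpolate with Bernstein's inequality and use the transference principle,
which applies because $C^b\subset H^{b'}$ for $\frac12<b'<b$. This yields
\begin{equation}\label{str}
\|P_Kz\|_{L_t^{2/(1-b)}L_x^\infty}\lesssim
K^{\frac{1+a}4+C(b-\frac12)}\|P_K\wt z\|_{C^bL^2}.
\end{equation}

\subsection{Probability tool-box}\label{toolbox}
We recall Nelson's argument, used in this setting in \cite{ST1}. By
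\eqref{conv}, $\|W_S-W_{\Pi_KS}\|_{L^2(\mu)}\lesssim K^{2a-1/2}$. Likewise,
$\|W_S-W\|_{L^2(\mu)}\lesssim N^{2a-1/2}$ if $S$ is admissible at scale $N$.
Since $W_{\Pi_KS}\ge-CK^{2a}$, hypercontractivity gives
$\mu(W_S<-C'K^{2a})\lesssim e^{-cK^{1/4}}$. As $2a<\frac14$, the densities
$d\rho_S/d\mu$ are bounded in $L^2(\mu)$. They converge to $d\rho/d\mu$ in
$L^1(\mu)$.

\begin{lemma}\label{BC}
For each dyadic $N$, consider at most $N^C$ multipliers $S$ admissible at
scale $N$, and events $E_S$. If $\sum_N\sum_S\rho_S(E_S)<\infty$, then
$\mu$-almost surely only finitely many $E_S$ occur.
\end{lemma}
\begin{proof}
By hypercontractivity, almost surely $W_S\le W+1$ for all these $S$ once $N$
is large. Moreover $\mu(E_S\cap\{W_S\le M\})\lesssim e^M\rho_S(E_S)$. Apply
the Borel--Cantelli lemma for each integer $M$.
\end{proof}

For a random variable $X$ attached to a largest frequency $K$, we write
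$X\la\Lambda$ if
\[
\|X\|_{L^r}\le C_\epsilon r^CK^\epsilon\Lambda\quad\text{for all }r\ge2 .
\]
The loss $\epsilon$ can be made arbitrarily small by taking $b$ close to
$\frac12$. We fix both at the end, in terms of $\alpha$. A bound under $\mu$
implies the same bound under $\rho_S$. By Sobolev embedding, a supremum over
$x$, or over a time parameter, costs only $K^\epsilon$ when the derivatives
in these variables are bounded by powers of $K$. For example, \eqref{conv}
gives, for $v=S\phi$ and $|\tau|\lesssim1$,
\begin{equation}\label{Linf}
\|U(\tau)P_Kv\|_{L^\infty}\la K^{a/2},\qquad
\|U(\tau)P_KS^2\cN(v)\|_{L^\infty}\la K^{3a/2}.
\end{equation}
We write $\wick{\cdots}$ for Wick products with respect to the variances
$c_k$, so that $\cN(v)=\wick{|v|^2v}$. We put $v^+=v$ and $v^-=\ov v$.

\begin{lemma}\label{tensor}
Let $v=S\phi$, $d\le3$, and
\[
X_{jk}=\sum_{p_1,\dots,p_d}\Gamma_{jkp_1\dots p_d}\,
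\wick{v^\pm_{p_1}\cdots v^\pm_{p_d}},
\]
where $|j|,|k|\lesssim K^C$, $|p_i|\lesssim K_i\lesssim K$ and
$\jb{p_1}\sim K_1$. Assume that on the support of $\Gamma$ each of $j,k$ is
determined by the other and the $p_i$. Assume that
$\sum_{p_1}|\Gamma|^2\le\Theta K_1$ whenever $p_2,\dots,p_d$ and one of
$j,k$ are fixed. Then
\[
\|X\|_{\ell^2\to\ell^2}\la\Theta^{1/2}(K_1\cdots K_d)^{a/2}.
\]
\end{lemma}
\begin{proof}
We use the random tensor estimate \cite[Proposition 4.14]{DNY2}, in the form
allowing Wick products \cite[Theorem 1.3]{Ka}. It bounds the $L^r$ norm of
$\|X\|$ by $r^C\log^C(2K)$ times the largest operator norm of
$\Gamma\prod c_{p_i}^{1/2}$, viewed as a map from the indices $(j,p_E)$ to
$(k,p_{E^c})$, for $E\subset\{1,\dots,d\}$. By Schur's test, the square of
this norm is at most the product of a sum over $p_E$, with $(k,p_{E^c})$
fixed, and a sum over $p_{E^c}$, with $(j,p_E)$ fixed. Put $|\Gamma|^2$ in
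the sum containing $p_1$, and sum over $p_1$ first. This gives
$\Theta K_1^{1-\alpha}$. Every other $p_i$ contributes $K_i^a$.
\end{proof}

\section{Key steps}\label{key}

\subsection{The enlarged linearized system}
Let $\alpha<1$. Let $S$ be admissible at scale $N$, let $u$ solve
\eqref{Gal}, and put $v=Su$, $\chi=S^2$, $V=|v|^2-\fc_S$. Then
$\partial_tv=i|D_x|^\alpha v+i\chi\cN(v)$. We consider smooth solutions of
\begin{equation}\label{zeq}
\partial_tz=i|D_x|^\alpha z+i\chi'\big(2Vz+v^2\ov z-2\dot\fc v\big)+f .
\end{equation}
Here $\chi':\Z\to[0,1]$ has bounded variation and equals $\chi$ on the
support of $S$, and $\dot\fc=\sum_{K\lesssim N}\dot\fc_K$ is a sum of real
constants.

Define
\[
h_K(k,k')=\tfrac12\big(\mathbf 1_{B_K}(k)+\mathbf 1_{B_K}(k')\big)
\mathbf 1_{|k-k'|\le K^{1/2}},\qquad h=\sum_Kh_K .
\]
Then $0\le h\le1$. We have $h(k,k')=1$ if
$|k-k'|\le\frac12\max(|k|,|k'|)^{1/2}$, and $h(k,k')\ne0$ only if
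$|k-k'|\lesssim\jb k^{1/2}$. The form
\[
\cB_K^\tau(f,g)=\sum_{k,k'}h_K(k,k')e^{i\tau(\omega_k-\omega_{k'})}
\big(f_k\ov g_{k'}+g_k\ov f_{k'}\big)e^{i(k-k')x}
\]
is symmetric, real-bilinear and real-valued. It is a sum of projections of
products of dyadic pieces of $U(\tau)f$ and $U(\tau)g$. Hence
\begin{equation}\label{Bbound}
\|\cB_K^\tau(f,g)\|_{H^{2\eta}}\lesssim
K^\eta\sum_{J,J'\sim K}\|P_Jf\|_{L^2}\|U(\tau)P_{J'}g\|_{L^\infty}.
\end{equation}
The additional unknowns are
\[
y_K(t,\tau)=\cB_K^\tau(\wt z(t),\wt v(t))-\dot\fc_K\quad(0\le\tau\le T),
\qquad Y(t)=\sum_Ky_K(t,t).
\]
Expanding in Fourier series gives
\[
2Vz+v^2\ov z-2\dot\fc v=2Yv+\bL z-2d(D_x)z,
\]
where $d(k)=\sum_{k'}h(k,k')c_{k'}=O(\jb k^{a-1/2})$ and
\begin{equation}\label{defL}
(\bL z)_k=\sum_{k_1-k_2+k_3=k}\Big[2(1-h_{12})\,z_{k_1}\wick{\ov v_{k_2}v_{k_3}}
+(1-h_{12}-h_{32})\,v_{k_1}\ov z_{k_2}v_{k_3}\Big],
\end{equation}
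with $h_{ij}=h(k_i,k_j)$. We call these the terms of type I and type II.
Since $\cB_K^\tau(\wt f,\wt g)=\cB_K^{\tau-t}(f,g)$, we obtain
\begin{equation}\label{system}
\begin{aligned}
\partial_t\wt z&=iU(-t)\chi'\big(\bL z-2d(D_x)z+2Yv\big)+\wt f,\\
\partial_ty_K&=2\cB_K^{\tau-t}(i\chi'Yv,v)+\bR_Kz+\cB_K^\tau(\wt f,\wt v),\\
\bR_Kz&:=\cB_K^{\tau-t}\big(i\chi'(\bL-2d(D_x))z,v\big)
+\cB_K^{\tau-t}\big(z,i\chi\cN(v)\big).
\end{aligned}
\end{equation}
We write \eqref{system} as $\xi'=\bA\xi+\bff$, where
$\xi=(\wt z,(y_K)_{K\lesssim N})$ and
$\bff=(\wt f,(\cB_K^\tau(\wt f,\wt v))_K)$. Each $y_K$ has frequencies at
most $K^{1/2}$. We use the norm
\[
\|\xi\|=\big\|\jb k^{-a}(1+|k|/N)^{1+a}z_k\big\|_{\ell^2}
+\sum_K\sup_\tau\|y_K(\tau)\|_{H^{2\eta}} .
\]
On frequencies $|k|\lesssim N$, the first term is equivalent to the $H^{-a}$
norm.

\subsection{The key estimates}
Let $S_0,S_1$ be admissible at scale $N$, put
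$S_\lambda=(1-\lambda)S_0+\lambda S_1$, and let $v_\lambda$ be the
corresponding solution. Dots denote derivatives in $\lambda$. Then
$z=\dot v_\lambda$ solves \eqref{zeq} with
\begin{equation}\label{lambda}
\chi'=\chi,\qquad \dot\fc_K=\sum_{k\in B_K}\dot c_k,\qquad
f=i\dot\chi\cN(v),\qquad z(0)=\dot S\phi .
\end{equation}

\begin{proposition}\label{keyA}
Assume that $0<a<\eta$. There are functionals $M_K(v)\ge0$,
$K\lesssim N$, such that $\|\bA\|_*\lesssim1+\sum_KM_K(v)$ and the following
hold.
\begin{itemize}
\item[(i)] $\|M_K\|_{L^r(\rho_S)}\lesssim r^CK^{-\kappa}$ for all $r\ge2$.
\item[(ii)] If $K\le cN$, then $M_K$ does not depend on $S,\chi',N$, and
\[
|M_K(v)-M_K(v')|\lesssim K^C(1+\|v\|+\|v'\|)^2\|v-v'\|,
\]
with norms in $C([0,T];H^{-a})$.
\item[(iii)] In the situation \eqref{lambda}, each $M_K$ is Lipschitz in
$(\lambda,v)$ with constant $N^C$ on the set $\|v\|_{L^\infty_tL^2_x}\le N$.
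\end{itemize}
\end{proposition}

\begin{proposition}\label{keyF}
\begin{itemize}
\item[(i)] Assume that $0<a<\eta$. In the situation \eqref{lambda},
$\|\xi(0)\|+\|\bff\|_*\la N^{-\kappa}$ under $\rho_{S_\lambda}$.
\item[(ii)] Assume that $\frac{24}{25}<\alpha<2$, $\alpha\ne1$, and
$S=\Pi_n$. Then, as an $L^2$-valued function,
$\|U(-t)(1-\Pi_n)\cN(v(t))\|_*\la n^{2a-\alpha/2}$ under $\rho_S$.
\end{itemize}
\end{proposition}

\subsection{Convergence of the Galerkin approximations}
For $N\le n<2N$, join $S_0=\Pi_N$ to $S_1=S_n$. Also join $\Pi_N$ to
$\Pi_{2N}$. These segments are admissible at scale $N$, with $2C_0$ in place
of $C_0$. Put $K_0=(\log N)^{C_1}$, with $C_1$ large.
Proposition~\ref{keyA}(i) gives
$\rho_S(M_K>K^{-\kappa/2})\lesssim e^{-K^c}$. By Lemma~\ref{BC}, almost
surely the following hold for all large $N$.
\begin{itemize}
\item[(a)] On each segment, at every $\lambda$ of a grid of mesh $N^{-C_2}$
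containing $0$,
\[
\sum_{K>K_0}M_K(v_\lambda)\le1,\qquad \|\xi(0)\|+\|\bff\|_*\le N^{-\kappa/2}.
\]
\item[(b)] At $\lambda=0$,
$\sum_KM_K(v_0)+\|v_0\|_{C([0,T];H^{-a})}\le(\log N)^{1/8}$.
\item[(c)] $\|\Pi_{2C_0N}\phi\|_{L^2}\le N$.
\end{itemize}
In (b) there is only one event for each $N$. Its complement has probability
$O((\log N)^{-2})$, because the left side has bounded moments by
Proposition~\ref{keyA}(i), \eqref{Linf} and invariance. By conservation of
mass, (c) bounds every $v_\lambda$ in $L^\infty_tL^2_x$.

We claim that
\begin{equation}\label{boot}
\|\dot v_\lambda\|_{C([0,T];H^{-a})}\le N^{-\kappa/4}
\quad\text{for }0\le\lambda\le1 .
\end{equation}
At $\lambda=0$ this follows from (a), (b) and \eqref{linear}. Suppose that
it holds on $[0,\lambda]$. Compare $\lambda$ with the preceding grid point.
The quantities in (a) are Lipschitz in $(\lambda,v)$ with constant $N^C$.
For $C_2$ large, they therefore satisfy (a) at $\lambda$ up to a factor $2$.
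Also $\|v_\lambda-v_0\|\le N^{-\kappa/4}$, so (b) and
Proposition~\ref{keyA}(ii) control the terms $K\le K_0$. Consequently
\begin{equation}\label{Abound}
\|\bA\|_*\le(\log N)^{1/4}.
\end{equation}
Now \eqref{linear} bounds $\dot v_\lambda$ by $N^{-\kappa/2+o(1)}$. This
improves \eqref{boot}, and the claim follows by continuity.

Integrating in $\lambda$ and summing over dyadic $N$, we see that
$S_nu^{(n)}$ converges in $C([0,T];H^{-a})$ at a polynomial rate. Its limit
is that of the sequence $S=\Pi_N$, and we call it $\Phi(t)\phi$. For
$\sigma_1<-a/2$ and $\epsilon>0$, \eqref{Linf}, invariance and
Lemma~\ref{BC} bound $S_nu^{(n)}$ by $n^\epsilon$ in
$C([0,T];H^{\sigma_1})$ for large $n$. Interpolation gives convergence in
$C([0,T];H^{\sigma_0})$. This proves Theorem~\ref{galerkin}, once the limit
is identified with that of Theorem~\ref{main}.

\subsection{Proof of the main theorem}
Let $v$ be the Galerkin solution with $S=\Pi_n$. It converges almost surely
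in $C(\R;H^{\sigma_0})$, by the preceding subsection if $\alpha<1$ and by
\cite[Theorem 3]{ST1} if $\alpha>1$. Put $z=e^{-2i\fc_nt}u_n-v$. Then
$z(0)=0$, and $z$ solves \eqref{zeq} with $\chi'=1$, $\dot\fc_K=0$ and
$f=f_0+f_1$, where
\[
f_0=i(1-\Pi_n)\cN(v),\qquad f_1=i\big(2v|z|^2+\ov vz^2+|z|^2z\big).
\]
Write $\|z\|_n=\|z\|_{L^2}+n^{-1}\|\partial_xz\|_{L^2}$. Since $v$ has
frequencies at most $n$,
\begin{equation}\label{f1}
\|f_1\|_n\lesssim(\|v\|_{L^\infty}+\|z\|_{L^\infty})\|z\|_{L^\infty}\|z\|_n .
\end{equation}
By Lemma~\ref{BC}, the bounds $\la$ at scale $n$ used below hold almost
surely for large $n$, up to a factor $n^\epsilon$.

\medskip\noindent$\bullet$ {\bf Case $\alpha<1$.}
The bound \eqref{Abound} remains true for $\chi'=1$, with $N\le n<2N$.
Indeed, the functionals with $K\le K_0$ are unchanged, and the others are
treated as in (a). The function $f_0$ has frequencies $n<|k|\le3n$. By
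Proposition~\ref{keyF}(ii), the first component of its contribution to
$\bff$ has norm $\la n^{3a/2-1/2}$.

Only modes of $v$ with $n-|k|\lesssim n^{1/2}$ enter
$\cB_K^\tau(\wt f_0,\wt v)$. By \eqref{conv}, this part of $U(\tau)\wt v$
and its time derivative are $\la n^{3a/2-1/4}$ in $L^\infty$. By
\eqref{young} and \eqref{Bbound}, the second component is
$\la n^{\eta+4a-3/4}$, which is smaller.

Let $E$ be the $C^b$ norm of $\xi$ on $[0,T']\subset[0,T]$. We have
$\|z\|_n\lesssim n^aE$, and \eqref{str} gives
$\|z\|_{L_t^{2/(1-b)}L_x^\infty}\lesssim n^{1/4+5a/4+\epsilon}E$. Passing
from $f_1$ to $\cB_K^\tau(\wt f_1,\wt v)$ costs at most
$n^{\eta+a/2+\epsilon}$. Thus \eqref{linear} and \eqref{f1} yield
\[
E\lesssim n^{C\epsilon}\big(n^{\frac{3a}2-\frac12}
+n^{\frac14+\eta+\frac{13a}4}E^2+n^{\frac12+\eta+4a}E^3\big).
\]
Since $\eta+\frac{19a}4<\frac14$ and $\eta+7a<\frac12$, continuity in $T'$
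gives $E\lesssim n^{3a/2-1/2+C\epsilon}$. Hence $z\to0$ in $C([0,T];L^2)$.

\medskip\noindent$\bullet$ {\bf Case $\alpha>1$.}
For every $B$, the integrals $\int e^{B\|v\|_{L^\infty}^2}d\rho_{\Pi_n}$ are
bounded in $n$. To see this, use
\[
\|v\|_{L^\infty}\le CK^{1/4}\|v\|_{L^4}+\|(1-\Pi_K)v\|_{L^\infty}.
\]
The first term is absorbed by $W_{\Pi_n}\ge\frac14\|v\|_{L^4}^4-C$. The
second is handled by Fernique's theorem, for $K$ large in terms of $B$.
Jensen's inequality, invariance and Lemma~\ref{BC} then give
$\int_0^T\|v\|_{L^\infty}^2dt=o(\log n)$ almost surely.

As long as $\|z\|_{L^\infty}\le1$, Duhamel's formula, \eqref{f1} and
Proposition~\ref{keyF}(ii) give
\[
\|z(t)\|_n\lesssim n^{-\alpha/2+\epsilon}
+\int_0^t(1+\|v\|_{L^\infty}^2)\|z\|_n\,dt' .
\]
Hence $\|z\|_n\lesssim n^{-\alpha/2+2\epsilon}$. Since
$\|z\|_{L^\infty}\lesssim n^{1/2}\|z\|_n$ and $\alpha>1$, this bound holds
on all of $[0,T]$. Therefore $z\to0$ in $C([0,T];H^{\sigma_0})$.

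\medskip\noindent$\bullet$ {\bf Properties of the limit.}
Let $\Phi_n(t)$ be the flow of \eqref{Gal} with $S=\Pi_n$. It converges
almost surely to $\Phi(t)$ and preserves $\rho_{\Pi_n}$. These measures
converge to $\rho$ in total variation, so $\Phi(t)$ preserves $\rho$.

By \eqref{conv}, $\wick{|\Pi_nu|^2\Pi_nu}-\wick{|\Pi_Ku|^2\Pi_Ku}$ tends to
zero in $L^2(\mu;H^{-1})$ as $K\to\infty$, uniformly in $n\ge K$. By
invariance, the same holds in probability in $L^1([0,T];H^{-1})$ along the
Galerkin flows and along $\Phi$. Letting first $n$ and then $K$ tend to
infinity in Duhamel's formula proves \eqref{Wick}.

Under $\rho_{\Pi_n}$, the laws of $\Phi_n(s)$ have uniformly integrable
densities with respect to $\mu$. Hence
$(\Phi_n(t)-\Phi(t))\circ\Phi_n(s)\to0$ in probability. By Lusin's theorem,
also $\Phi(t)\circ\Phi_n(s)\to\Phi(t)\circ\Phi(s)$ in probability. The group
law passes to the limit. This completes the proof of Theorem~\ref{main}.
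\qed

\section{Time oscillations along the stationary flow}\label{osc}

\subsection{Reduction to the free evolution}

\begin{lemma}\label{average}
Let $F(t,g)$ be a Banach-valued polynomial in the modes $|k|\lesssim K$ of
$g$, continuous in $t$. Let $g=S\phi$ and $\theta\ge K^{-1}$. Assume that,
uniformly in $t,t'\in[0,T]$ and in intervals $I\subset[0,T]$,
\begin{gather}
\|F(t,g)\|\la\Lambda,\qquad
\big\|\partial_gF(t,g)\big[iU(-t')\chi\cN(U(t')g)\big]\big\|\la K^a\Lambda,
\label{H1}\\
\Big\|\int_IF(t,g)\,dt\Big\|\la\Lambda(\theta|I|)^{1/2}.\label{H2}
\end{gather}
Then, under $\rho_S$,
\[
\|F(t,\wt v(t))\|_*\la\Lambda\min\big(1,(\theta K^a)^{1/3}\big).
\]
\end{lemma}
\begin{proof}
At every time, the law of $\wt v(t)$ has a density bounded in $L^2$ with
respect to the law of $g$. The bound by $\Lambda$ follows, and we may assume
that $\theta\le1$. Freeze $\wt v$ at the left endpoint of $I$ and express
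the error through $\partial_t\wt v$. This gives
\[
\Big\|\int_IF(t,\wt v(t))\,dt\Big\|\la
\Lambda\big((\theta|I|)^{1/2}+K^a|I|^2\big).
\]
The first term dominates when $|I|\le\delta:=(\theta K^{-2a})^{1/3}$. Split
longer intervals into pieces of length $\delta$. In both cases we obtain
$\Lambda(\theta K^a)^{1/3}|I|^{1/2}$. Interpolate with the trivial bound
$\Lambda|I|$ to raise the exponent of $|I|$ above $b$, and apply
Kolmogorov's continuity criterion.
\end{proof}

\subsection{The cubic term}
Let $\cN_L$ be the part of $\cN=\wick{|v|^2v}$ in which the second largest
of the three frequencies lies in $B_L$.

\begin{lemma}\label{cubic}
Let $(w,\delta)$ be either $(|\int_Ie^{it\Omega}dt|^2,|I|)$ or
$((\gamma+|\Omega|)^{-2},\gamma^{-1})$, and let $K_*=\max(K,L)$. The sum of
$\nu_{k_1}\nu_{k_2}\nu_{k_3}w$ over the triples in $\cN_L$ with $k\in B_K$
is
\[
\lesssim\delta K_*^aL^{2a-\alpha}\log(2K_*).
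\]
The sum over all triples with $|k_1|,|k_2|,|k_3|\le n<|k|$ is
$\lesssim\delta n^{3a-\alpha}\log(2n)$.
\end{lemma}
\begin{proof}
If $L\ll K$, sum first over the second largest frequency, with $k$ varying
accordingly. Lemma~\ref{count}(iii) and \eqref{sumOmega} give
$\delta L^{a-\alpha}$. The other two frequencies contribute $L^aK^a$. In the
second assertion the largest frequency is within $2L$ of $\pm n$, so $K^a$
is replaced by $Ln^{-\alpha}$.

Otherwise the two largest frequencies are $\sim L$. One of them is $k_1$ or
$k_3$, say $k_1$. For fixed $m=k_3-k_2$, Lemma~\ref{count}(i) bounds the sum
over $k_1$ by $\delta L^{1+a-\alpha}/\jb m$. The sum over $k_2,k_3$ is
$O(L^{a-\alpha})$. Sum over $|m|\lesssim L$ and use $1-\alpha\le a$.
\end{proof}

Let $0<a<\eta$. Given $K$, take a dyadic $L_0\sim K^{5/12}$ and put
$V_\flat=\wick{|\Pi_{L_0}v|^2}$. On output frequencies $\sim K$, write
\[
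\cN(v)=2V_\flat v+\cN^\flat .
\]
For bounded $K$ we take $V_\flat=0$. We will use the inequality
\begin{equation}\label{num1}
K^{\eta+\frac{3a}2}L^a(K^aL^{-\alpha})^{1/3}\lesssim K^{-1/300}
\qquad\text{for }L\ge L_0 .
\end{equation}
The left side decreases in $L$ and increases in $a$. For $a=\eta$ and
$L=K^{5/12}$ it equals $K^{-1/300}$.

\begin{lemma}\label{flat}
For $J\sim K$ and a bounded multiplier $\psi$, the function
$U(\tau-t)P_J\psi\cN^\flat$ is a sum of pieces indexed by $L\ge L_0$. As a
function of $t$ with values in $L^\infty_{\tau,x}$, the piece $L$ satisfies
$\|\cdot\|_*\la K^{-\eta-a}K_*^{-\kappa}$, where $K_*=\max(K,L)$. It depends
only on the modes $|k|\lesssim K_*$ of $v$.
\end{lemma}
\begin{proof}
The pieces come from $\cN_L$, $L>L_0$, and from $(\Pi_{L_0}v)^2\ov v$, which
we index by $L=L_0$. Fix $\tau,x$ and apply Lemma~\ref{average} at scale
$K_*$, with $\Lambda=K_*^{a/2}L^a$ and $\theta=L^{-\alpha}$. Condition
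\eqref{H2} is Lemma~\ref{cubic}. For the piece $L_0$ it follows from
$|\Omega|\gtrsim K^\alpha$.

For \eqref{H1}, note that the expectation of a product of Wick monomials is
a sum of products of variances. Thus the $L^2(\mu)$ norm can only increase
if we replace the coefficients by upper bounds for their moduli and relax
the frequency restrictions. The derivative is then majorized by products at
$x=0$ of a Wick square and a frequency truncation of $\cN$. H\"older's
inequality, hypercontractivity and \eqref{conv} bound these by
$K_*^a\Lambda$. The bound for $F$ itself is immediate from \eqref{conv}.

The resulting bound is $K_*^{a/2}L^a(K_*^aL^{-\alpha})^{1/3}$. We conclude
by \eqref{num1}, applied with $K_*$ in place of $K$.
\end{proof}

\subsection{Proof of Proposition~\ref{keyF}(ii)}
We use a regularized normal form, in the spirit of the resolvent method of
\cite{KV}. Let $F=U(-t)(1-\Pi_n)\cN(v)$. For $\gamma\ge1$, let $G(t,\wt v)$
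be obtained by dividing each monomial of $F$ by $\gamma+i\Omega$. Then
\[
F=\gamma G+\frac d{dt}\big[G(t,\wt v(t))\big]-\partial_gG[\partial_t\wt v].
\]
Lemma~\ref{cubic} gives $\|G\|_{L^2}\la\gamma^{-1/2}n^{(3a-\alpha)/2}$. We
claim that
\begin{equation}\label{dG}
\|\partial_gG[\partial_t\wt v]\|_{L^2}\la n^a\gamma^{-1/2}n^{(3a-\alpha)/2}.
\end{equation}
Take $\gamma=\max(n^a,|I|^{-1})$. Then
$\|\int_IF\|_{L^2}\la|I|^{1/2}n^{2a-\alpha/2}$, and we conclude as in
Lemma~\ref{average}.

It suffices to prove \eqref{dG} in $L^2(\mu)$. The derivative replaces a
factor of frequency $k_j$ by $\cN_{k_j}$ or its conjugate. Expand the
product in Wick monomials, and put $w=(\gamma+|\Omega|)^{-2}$.

The term without contraction is acceptable by Lemma~\ref{cubic}, since
$\cN_{k_j}$ has variance $\lesssim n^{2a}\nu_{k_j}$. The terms with two
contractions vanish, since the remaining factor is $v_k$ with $|k|>n$.

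Suppose that $\cN_{k_j}$ is contracted with the factor of frequency $k_i$
only. Let $k_l$ be the third frequency, and let $m$ be the signed sum of
$k_i$ and $k_j$, so that $k=m\pm k_l$. By Cauchy--Schwarz in $k_i$ and
\eqref{conv}, the variance is
\[
\lesssim n^a\sum_{|k_1|,|k_2|,|k_3|\le n<|k|}
\jb m^{a-\alpha}\nu_{k_i}\nu_{k_l}\,w .
\]
If $|m|\ge n/100$, then $\jb m^{a-\alpha}\lesssim n^a\nu_{k_j}$ and
Lemma~\ref{cubic} applies. Otherwise $\nu_{k_l}\sim n^{-\alpha}$ and
$|m|\ge n-|k_l|$. The sum of $\jb{n-|k_l|}^{a-\alpha}\nu_{k_l}$ over these
$k_l$ is $O(n^{2a-\alpha})$. It remains to show that, for fixed $k_l$,
\[
\sum_{k_i,k_j}\nu_{k_i}w\lesssim\gamma^{-1}n^{2a}\log(2n).
\]
For $|k_j|\le n/8$, sum first over $k_j$ using Lemma~\ref{count}(iii). For
$|k_j|>n/8$, both $k_i$ and $k_j$ are $\sim n$, and one of them is $k_1$ or
$k_3$. Sum over it using Lemma~\ref{count}(i), and then over the other. This
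gives $\gamma^{-1}n^{-\alpha}\sum_{|m'|\lesssim n}n^{1+a}/\jb{m'}$, as
required. \qed

\section{Multilinear estimates for the first equation}\label{secL}

From now on $0<a<\eta$. We split $\bA$ into blocks. We show that a block
involving frequencies of $v$ up to scale $K$ satisfies
$\|\cdot\|_*\la K^{-\kappa}$. The complex-linear and antilinear parts are
estimated separately. In this section we discard the bounded outer factor
$\chi'$.

The operator $d(D_x)$ is bounded. Splitting $Y$ at frequency $L/4$ gives
\[
\|YP_Lv\|_{H^{-a}}\lesssim L^{-a}\|P_Lv\|_{L^\infty}\|Y\|_{H^{2\eta}} .
\]
Thus the block $Y\mapsto YP_Lv$, whose outputs have frequencies
$\lesssim N$, has norm $\la L^{-a/2}$. It remains to treat $\bL$.

\subsection{Counting on the support of the kernel}
In \eqref{defL}, let $j$ be the frequency of $z$ and $k$ the output
frequency. Let $p\in B_L$ and $q\in B_Q$, with $Q\le L$, be the frequencies
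of the two factors $v$. Denote this part of $\bL$ by $\bL_{L,Q}$, and put
$\bL_L=\sum_{Q\le L}\bL_{L,Q}$.

The operator $\bL_{L,Q}$ is built from multiplications by $P_Lv$ and $P_Qv$,
Fourier projections of $L^2$ functions, and a Wick correction of size
$O(L^a)$ when $Q=L$. By \eqref{Linf}, it satisfies \eqref{H1} on $L^2$ with
$\Lambda=(LQ)^{a/2}$.

\begin{lemma}\label{support}
Fix $q$ and one of $j,k$. Count the $p$ for which the coefficient in
\eqref{defL} is nonzero and $\Omega$ lies in a given unit interval. Their
number is
\begin{itemize}
\item[(i)] $\lesssim L^a$ if we require $|j|,|k|\ge4L$;
\item[(ii)] $\lesssim L^{1/2+a}$ if $k$ is fixed;
\item[(iii)] $\lesssim L^{1+a}Q_1^{-1/2}$ if $j$ is fixed and
$\max(\jb q,\jb j)\sim Q_1\lesssim L$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is Lemma~\ref{count}(iii).

In (ii), either $p+j$ or $p-j$ is fixed. Lemma~\ref{count} applies, unless
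$p-j$ is fixed and $|p-j|\le cL^{1/2}$. In that case $h(p,j)=1$. The
coefficient then vanishes unless the term is of type II and $h(q,j)\neq0$.
This forces $|p-q|\lesssim L^{1/2}$, which leaves $O(L^{1/2})$ values.

In (iii), either $p+k$ is fixed, or $p-k$ is fixed and $|p-k|=|q-j|$.
Lemma~\ref{count} applies, unless we are in the second case and
$|q-j|\le cQ_1^{1/2}$. Then $h(q,j)=1$. The coefficient vanishes unless the
term is of type II and $h(p,j)\ne0$, which again leaves $O(L^{1/2})$ values.
\end{proof}

\subsection{High-low-low interactions}
Restrict $\bL_L$ to $|j|\ge8L$. Then $|j|\sim|k|$, so by almost
orthogonality it suffices to estimate the norm on $L^2$. We verify
\eqref{H2} with $\Lambda=L^a$ and $\theta=L^{-\alpha}$.

For $|j|\le L^{11/a}$, use Lemmas~\ref{tensor} and~\ref{support}(i),
together with \eqref{sumOmega}. Now let $|j|>L^{11/a}$. For type II,
$|\Omega|\gtrsim|j|^\alpha$ and a crude sum over $p,q$ suffices. For type I,
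$|\omega_j-\omega_k|\lesssim L^{-10}$, so we may remove this difference from
the phase with an acceptable error. What remains is multiplication by a
trigonometric polynomial of degree $O(L)$. Its variance at each point is
\[
\lesssim\sum_{p,q}\nu_p\nu_q\Big|\int_Ie^{it(\omega_p-\omega_q)}dt\Big|^2
\lesssim|I|L^{2a-\alpha}.
\]
Thus \eqref{H2} holds, with constants independent of $N$.
Lemma~\ref{average} gives the bound $L^{a+(2a-1)/3}\le L^{-\kappa}$.

\subsection{The remaining interactions}
Restrict $\bL_{L,Q}$ to $|j|<8L$, $j\in B_J$ and $k\in B_{J'}$. Put
$Q_1=\max(Q,J)$. On $H^{-a}$, Lemmas~\ref{tensor} and~\ref{support} allow us
to apply Lemma~\ref{average} with
\[
\Lambda=(LQ)^{a/2}(J/J')^a,\qquad \theta=L^aQ_1^{-1/2}.
\]
If $Q_1\sim L$, the resulting bound is
$L^{2a+(2a-1/2)/3}=L^{8a/3-1/6}\le L^{-\kappa}$. If $Q_1\ll L$, then
$J'\sim L$ and the bound is
\[
L^{-a/2}Q_1^{3a/2}\min\big(1,L^{2a/3}Q_1^{-1/6}\big).
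\]
This is at most $L^{-a/8}$ for $Q_1\le L^{1/4}$, and at most
$L^{(13a-1)/24}$ otherwise. There are $O(\log^3(2L))$ such blocks for each
$L$.

\section{Multilinear estimates for the density}\label{secR}

We write $\cB_K$ for $\cB_K^{\tau-t}$. Its output frequency $m$ satisfies
$|m|\le K^{1/2}$, so the $H^{2\eta}$ norm costs at most $K^\eta$. We prove
the estimates for fixed $\tau$; the supremum over $\tau$ costs only the loss
included in $\la$. When $K$ is bounded, the blocks with bounded frequencies
are trivial, and the others are treated as below.

\subsection{The action of $Y$}
For a deterministic real function $Y$, the Gaussian expectation of
$\cB_K(i\chi'Yv,v)$ is $\mathfrak m_K(D_x)Y$, where
\[
\mathfrak m_K(m)=i\sum_{k-k'=m}h_K(k,k')
e^{i(\tau-t)(\omega_k-\omega_{k'})}\big(\chi'_kc_{k'}-\chi'_{k'}c_k\big).
\]
Since $\chi'$ and $S^2$ have bounded variation, we obtain the first
cancellation:
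\begin{equation}\label{mean}
|\mathfrak m_K(m)|\lesssim|m|K^{-\alpha}\lesssim K^{a-1/2}.
\end{equation}
Consider the Wick ordered part, with $Y$ localized to $B_J$, $J\ll K$. Both
Gaussian frequencies are $\sim K$. Fix one of them and either the input or
the output frequency. The other then takes $O(\max(J,K^{1/2}))$ values. By
Lemma~\ref{tensor}, the norm on $H^{2\eta}$ is
\[
\la K^{\eta+a}J^{-2\eta}\big(\max(J,K^{1/2})/K\big)^{1/2}
\lesssim K^{a-\eta}+K^{\eta+a-1/4}.
\]
For $J\gtrsim K$ we do not subtract the expectation. By \eqref{Bbound} and
\eqref{Linf}, the norm is
$\la K^{\eta+a/2}J^{a/2-2\eta}\lesssim J^{a-\eta}$. These bounds are
acceptable, and by invariance they imply the same bounds for $\|\cdot\|_*$.

\subsection{The low-frequency potential}\label{comm}
The type I terms of $\bL_L$ with $L\le L_0$ sum to $2V_\flat z$ on output
frequencies $\sim K$. We combine them with the part $2V_\flat v$ of $\cN$.
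Put $\beta(k,k')=h_K(k,k')e^{i(\tau-t)(\omega_k-\omega_{k'})}$. Then
\begin{multline*}
\cB_K(i\chi'V_\flat z,v)+\cB_K(z,i\chi V_\flat v)\\
=2\,\mathrm{Re}\sum_{j,p,l}i\big[\beta(j+l,p)\chi'_{j+l}
-\beta(j,p-l)\chi_{p-l}\big](V_\flat)_l\,z_j\ov v_p\,e^{i(j+l-p)x}.
\end{multline*}
The two values of $\beta$ have the same difference of arguments
$m=j+l-p$. Their phases differ by
$O(|l||m|K^{\alpha-2})=O(L_0K^{-1/2-a})$. Also $\chi'_p=\chi_p$ whenever
$v_p\ne0$. This gives the second cancellation: the bracket is
\[
\lesssim L_0K^{-1/2-a}+\mathrm{osc}(p).
\]
Here $\mathrm{osc}(p)$ is the total variation of $\chi$, $\chi'$ and
$\mathbf 1_{B_K}$ within distance $CK^{1/2}$ of $p$, so that
$\sum_p\mathrm{osc}(p)^2\lesssim K^{1/2}$.

The product $(V_\flat)_l\ov v_p$ is already Wick ordered. Apply
Lemma~\ref{tensor} with $p_1=p$ and $\Theta=L_0^2K^{-1-2a}+K^{-1/2}$. The
norm from $H^{-a}$ to $H^{2\eta}$ is
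\[
\la K^{\eta+\frac{3a}2}L_0^a\big(L_0K^{-\frac12-a}+K^{-\frac14}\big)
\lesssim K^{-1/150}.
\]

\subsection{The other terms of $\bR_K$}
By \eqref{Bbound} and Lemma~\ref{flat}, the pieces of
$z\mapsto\cB_K(z,i\chi\cN^\flat)$ have norm $\la K_*^{-\kappa}$. The term
containing $d(D_x)$ has norm $\la K^{\eta+5a/2-1/2}$.

It remains to treat $z\mapsto\cB_K(i\chi'\bL_Lz,v)$. Its Gaussian
frequencies are $p,q$, from $\bL_L$, and $k'$, with $|k'|\sim K$. The output
$k$ of $\bL_L$ equals $k'+m$. In the interaction representation, each
monomial oscillates with the phase $\pm\Omega$ of the corresponding term of
$\bL_L$. By \eqref{Bbound} and \eqref{Linf}, condition \eqref{H1} holds at
scale $\max(K,L)$ with
\[
\Lambda=K^{\eta+a/2}L^a\max(K,L)^a .
\]

\noindent$\bullet$ {\bf Case $L\ll K$.}
The factor of frequency $k'$ is independent of the other two. For $L>L_0$,
Lemmas~\ref{tensor} and~\ref{support}(i) give \eqref{H2} with
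$\theta=L^{-\alpha}$. For $L\le L_0$, only type II remains. There
$|\Omega|\gtrsim K^\alpha$, and we may take $\theta=L_0^{-\alpha}$.
Lemma~\ref{average} and \eqref{num1} give the bound $K^{-1/300}$.

\medskip\noindent$\bullet$ {\bf Case $L\gtrsim K$.}
We group the values $K/100<L\le100K$ into one block. We claim that
\eqref{H2} holds with $\theta=L^{a-1/2}$.

For the Wick ordered cubic part, apply Lemma~\ref{tensor} with $p_1=p$ and
with matrix indices $j,m$. Fix $q$ and $k'$. If $m$ is fixed, then so is
$k$, and Lemma~\ref{support}(ii) applies. If $j$ is fixed, then $p$ takes
$O(K^{1/2})$ values, because $|m|\le K^{1/2}$. This proves the claim for
that part.

It remains to consider contractions with the factor of frequency $k'$. Such
a contraction leaves a pair $v,z$ whose frequencies differ by $m$. For
$L>100K$ the weight $h$ of this pair equals $1$, and the coefficient in
\eqref{defL} vanishes. Thus all the contractions lie in the grouped block.
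By \eqref{defL}, they consist of two terms. The first is
$2\mathfrak m_K(D_x)Y^\flat$, where
\[
Y^\flat=\sum_{k_1,k_2}(1-h_{12})
\big(z_{k_1}\ov v_{k_2}+v_{k_1}\ov z_{k_2}\big)e^{i(k_1-k_2)x}
\]
is real. The second is a sum of products $v_{k_2+m}\ov z_{k_2}$ and their
conjugates, with coefficients bounded by
$C\sum_{|k'|\sim K}h(k',k_2)c_{k'}\lesssim K^{a-1/2}$. In both terms all
frequencies are $\lesssim K$. By \eqref{mean} and Cauchy--Schwarz, each
output coefficient is $\la K^{a-1/2}K^{a/2}K^a\|z\|_{H^{-a}}$. Summing over
$|m|\le K^{1/2}$ gives the operator norm
$K^{\eta+5a/2-1/4}\lesssim\Lambda\theta^{1/2}$. The claim follows.

Lemma~\ref{average} now gives the bound
\[
K^{\eta+a/2}L^{2a}L^{(2a-1/2)/3}\lesssim L^{\eta+\frac{19a}6-\frac16}.
\]
The exponent is negative because $a<\eta=\frac1{25}$.

\subsection{Proof of Proposition~\ref{keyA}}
Let $M_K$ be the sum of the bounds for the blocks with largest scale $K$.
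For a block estimated through Lemma~\ref{average}, we take its norm
$\|\cdot\|_*$. For the others, we take the $L_t^{1/(1-b)}$ norm of the
operator norm. The high-low-low block of Section~\ref{secL} is measured on
$L^2$, and the other blocks acting on $z$ are measured on $H^{-a}$. There
are $O(\log^C(2K))$ blocks at scale $K$, so (i) follows after fixing
$\epsilon$ and $b-\frac12$ small.

Each block is a polynomial of degree at most three in $\Pi_{CK}v$, with
multilinear norms $O(K^C)$. The blocks of the first equation depend on $S$
only through the variances $c_k$, $|k|\le CK$. Those of the second equation
depend on $c_k,\chi_k,\chi'_k$ for $|k|\le CK$. This gives (ii) and (iii).
\qed

\subsection{Proof of Proposition~\ref{keyF}(i)}
The multipliers $\dot S$ and $\dot\chi$ have bounded variation and are
supported in $|k|\sim N$. Hence only the indices $K\sim N$ contribute. We
have $\|\dot S\phi\|_{H^{-a}}\la N^{-a/2}$. By the choice of $\dot\fc_K$,
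the function $y_K(0,\tau)$ is a Wick ordered quadratic form. Each of its
$O(N^{1/2})$ Fourier coefficients has variance $O(N^{2a-1})$. Its
$H^{2\eta}$ norm is therefore $\la N^{\eta+a-1/4}$.

Write $f=2i\dot\chi V_\flat v+i\dot\chi\cN^\flat$ on frequencies $\sim K$.
The first term has $H^{-a}$ norm $\la N^{-a/2}L_0^a\sim N^{-a/12}$, and the
second is covered by Lemma~\ref{flat}. By the symmetry of $\cB_K$,
\[
\cB_K(f,v)=\big[\cB_K(i\dot\chi V_\flat v,v)+\cB_K(v,i\dot\chi V_\flat v)\big]
+\cB_K(v,i\dot\chi\cN^\flat).
\]
The bracket is the operator of Section~\ref{comm}, with both multipliers
equal to $\dot\chi$, applied to $z=v$. The last term is controlled by
\eqref{Bbound} and Lemma~\ref{flat}. Both operators therefore satisfy
$\|\cdot\|_*\la N^{-\kappa}$. They act only on the frequencies $\sim N$ of
$v$. By \eqref{Linf}, this part of $\wt v$ is $\la N^{-a/2}$ in $H^{-a}$,
and its time derivative is $\la N^{a/2}$. Its $C^bH^{-a}$ norm is thus
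$\la1$, and \eqref{young} completes the proof. \qed

\end{document}
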